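\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\MM}{\mathbb M}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\stp}[1]{\medskip\noindent\emph{#1}}

\begin{document}

\title[The best constant in the Yamabe surgery formula]{On the best constant in the surgery formula for the Yamabe invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma_{n,k}$ be the best constant such that $\sigma(N)\ge\min\{\sigma(M),\Sigma_{n,k}\}$ for all surgeries of dimension at most $k$ on closed $n$-manifolds. We prove that $\Sigma_{n,k}=\Sigma_{n,2}$ for $2\le k\le n/2-1$, and that
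\[
\Sigma_{n,k}\ge\sigma(S^n)-C\,\frac{1+(2k-n)_+^2}{n^2}
\]
for all $k\le n-3$, with an absolute constant $C$. The proof replaces the core disc of a handle by a piece of an arithmetic hyperbolic manifold.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main result}

Let $\sigma$ denote the smooth Yamabe invariant. Suppose that $N$ is the connected sum of two closed $n$-manifolds $M_1$, $M_2$ along a closed submanifold $W$ of dimension $k\le n-3$ with trivialized normal bundle, and put $M=M_1\amalg M_2$. Ammann, Dahl and Humbert \cite[Theorem 1.3]{ADH} proved that
\begin{equation}\label{adh}
\sigma(N)\ge\min\{\sigma(M),\Lambda_{n,k}\}
\end{equation}
for certain constants $\Lambda_{n,k}>0$, with $\Lambda_{n,0}=\sigma(S^n)$.

Surgery on a $k$-sphere is a special case of this operation. Conversely, a handle decomposition of $W$ splits the connected sum along $W$ into surgeries of dimension at most $k$. We define $\Sigma_{n,k}$ as the largest number not exceeding $\sigma(S^n)$ such that
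\[
\sigma(N)\ge\min\{\sigma(M),\Sigma_{n,k}\}
\]
whenever $N$ arises from a closed, possibly disconnected, $n$-manifold $M$ by surgeries of dimension at most $k$. This is the best constant in \eqref{adh} for submanifolds of dimension at most $k$. It is non-increasing in $k$.

\begin{theorem}\label{main}
Let $n\ge6$.
\begin{enumerate}
\item For $2\le k\le n/2-1$ we have
\[
\Sigma_{n,k}=\Sigma_{n,2}\ge\min\{\Lambda_{n,1},\Lambda_{n,2}\}
\ge\sigma(S^n)\exp\Big(-\frac{2(n+2)}{n^2(n-2)(n-4)}\Big).
\]
\item There is an absolute constant $C$ such that for all $0\le k\le n-3$
\[
\Sigma_{n,k}\ge\sigma(S^n)-C\,\frac{1+(2k-n)_+^2}{n^2}.
\]
\end{enumerate}
\end{theorem}

Thus, below the middle dimension, no surgery costs more than surgery on circles and $2$-spheres. The next proposition shows that Theorem \ref{main} cannot be obtained by estimating, or even computing, the constants $\Lambda_{n,k}$.

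\begin{proposition}\label{upper}
For $1\le k\le n-3$ we have
\[
\Lambda_{n,k}\le\mu(\R^{k+1}\times\Sp^{n-k-1})\le
\sigma(S^n)\exp\Big(-\frac{(k+1)(k-3)}{8n(n-2)(n-3)}\Big).
\]
\end{proposition}

Here $\mu$ is the conformal Yamabe constant. Since $\sigma(S^n)\sim2\pi en$, for $k=n/2+O(1)$ we get
\[
\sigma(S^n)-\Lambda_{n,k}\ge\frac{\pi e}{16}-o(1),
\qquad
\sigma(S^n)-\Sigma_{n,k}=O(n^{-2}).
\]
The explicit bound in Theorem \ref{main}(1) is strictly larger than the bound in Proposition \ref{upper} whenever $6\le k\le n/2-1$. For $k=6$ this amounts to $(5n-8)(n-12)>0$.

Section \ref{sec.const} estimates the Yamabe constants of the model spaces. Section \ref{sec.hyp} constructs the hyperbolic manifolds we need, and Section \ref{sec.glue} glues them to a given manifold. The main theorems are proved in Section \ref{sec.proof}, and Proposition \ref{upper} in the appendix.

\subsection{Basic notions and earlier surgery formulas}

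Put $a=4(n-1)/(n-2)$ and $p=2n/(n-2)$. For a Riemannian $n$-manifold $(M,g)$, not necessarily complete, set
\[
E(u)=\int_M\big(a|du|^2+\Scal u^2\big),\qquad J(u)=\frac{E(u)}{\|u\|_p^2},\qquad
\mu(M,g)=\inf J(u),
\]
where $u\ne0$ has compact support. The number $\mu(M,g)$ is a conformal invariant, and for closed $M$ one defines $\sigma(M)=\sup_g\mu(M,g)$. We write $\Sp^n$ for the round sphere and $Y_n=\mu(\Sp^n)=\sigma(S^n)$. By Aubin \cite{Au}, always $\mu(M,g)\le Y_n$. We will often use that for a Lipschitz function $\vartheta$
\begin{equation}\label{ims}
E(u\cos\vartheta)+E(u\sin\vartheta)=E(u)+a\int|d\vartheta|^2u^2 .
\end{equation}

Gromov--Lawson \cite{GL} and Schoen--Yau \cite{SY1} showed that surgery of codimension at least three preserves positivity of $\sigma$. Kobayashi \cite{Ko} proved \eqref{adh} for $k=0$, and Petean--Yun \cite{PY} proved it with $0$ in place of $\Lambda_{n,k}$.

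The constants $\Lambda_{n,k}$ are defined through the Yamabe equation on the model spaces
\[
\MM_c=\HH^{k+1}_c\times\Sp^m,\qquad m=n-k-1\ge2,\quad 0\le c\le1,
\]
where $\HH_c^{k+1}$ is the simply connected space of curvature $-c^2$. The scalar curvature of $\MM_c$ is $s_c=m(m-1)-k(k+1)c^2$. Write $\mu_c=\mu(\MM_c)$. Since $\MM_1$ is conformal to $\Sp^n\setminus\Sp^k$, we have $\mu_1=Y_n$. Moreover,
\begin{equation}\label{known}
\Lambda_{n,k}\le\mu_0,\qquad\text{and}\qquad
\Lambda_{n,k}=\inf_{0\le c\le1}\mu_c\quad\text{if }k\le n-4;
\end{equation}
see \cite[Section 3.3]{ADH}, \cite{ADH2} and \cite[Theorem 3.1]{AG}. Explicit lower bounds for these constants were found in \cite{ADH1,ADH3,PR}. For example, \cite{ADH1} gives $\Lambda_{8,3}>95.7$. Theorem \ref{main} gives $\Sigma_{8,3}>129.0$, while $Y_8\approx130.7$.

\subsection{Stronger version of the main result}

The neck constructed in \cite{ADH} passes through all the spaces $\MM_c$, including the flat model $\MM_0$. We show that for $k\ge3$ all models of positive scalar curvature with $c<1$ can be avoided, at the price of surgeries of lower dimension. Define
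\[
c_k=\min\Big\{1,\sqrt{\frac{m(m-1)}{k(k+1)}}\Big\},\qquad
\lambda_{n,k}=\inf_{c_k\le c\le1}\mu_c .
\]
If $k\le n/2-1$, then $c_k=1$ and $\lambda_{n,k}=Y_n$.

\begin{theorem}\label{strong}
For $3\le k\le n-3$ we have $\Sigma_{n,k}\ge\min\{\Sigma_{n,k-1},\lambda_{n,k}\}$.
\end{theorem}

The idea is to glue in $B_0\times S^m$ instead of $D^{k+1}\times S^m$. Here $B_0$ is a punctured hyperbolic manifold whose first homology has been killed by surgery on closed geodesics. The neck can then keep expanding and never has to become flat. Because $H_1(B_0)=0$, the unwanted topology can be removed afterwards by surgeries of dimension less than $k$.

\subsection{Topological applications}

Starting from a disjoint union of spheres, Theorem \ref{main} gives the following.

\begin{corollary}
Let $n\ge6$. If $N^n$ bounds a compact manifold built from handles of index at most $n/2+1$, then $\sigma(N)\ge\sigma(S^n)-Cn^{-2}$.
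\end{corollary}

This covers all products of two spheres, all linear sphere bundles over closed manifolds of dimension at most $n/2+1$, and all boundaries of Stein domains.

\subsection{Comparison to other results}

The neck in Section \ref{sec.glue} is an initial segment of the neck of \cite{ADH}. Changing a metric slowly across a wide hyperbolic collar is a device of Farrell and Jones \cite{FJ}. Replacing a cell by an aspherical piece and then killing a perfect fundamental group is modelled on the theorem of Kan and Thurston \cite{KT}. The dimension $(n-2)/2$ is familiar from the work of Schoen and Yau on limit sets \cite{SY2}. Proposition \ref{second} perturbs Obata's integral identity \cite{Ob}.

We do not determine $\Sigma_{n,2}$, and we prove no upper bound matching Theorem \ref{main}(2). For $k$ well above $n/2$ we do not prove that $\Sigma_{n,k}>\Lambda_{n,k}$.

\section{The constants $\mu_c$ and $\lambda_{n,k}$}\label{sec.const}

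Let $1\le k\le n-3$. We write $r$ for the distance to a fixed point of $\HH_c^{k+1}$, and $\sh_c(r)=c^{-1}\sinh cr$. A function on $\MM_c$ is called \emph{radial} if it depends only on $r$ and on the point in $\Sp^m$. The spherical part of the energy is
\[
E_S(u)=\int\big(a|d_{\Sp^m}u|^2+m(m-1)u^2\big).
\]

\subsection{Minimizers}

The spectrum of $\HH^{k+1}_c$ starts at $k^2c^2/4$, and
\begin{equation}\label{gap}
s_c+\frac a4k^2c^2=(m-1)\Big(m-\frac{kc^2}{n-2}\Big)\ge\frac a4(m-1)^2 .
\end{equation}
Hence $E$ is equivalent to the square of the $H^1$-norm on $\MM_c$.

For $c>0$ the space $\MM_c$ is homothetic to the product of $\HH_1^{k+1}$ and a sphere of radius $c$. So $c^{-2m/n}\mu_c$ is an infimum of non-decreasing affine functions of $c^{-2}$, and $\mu_c$ is continuous on $(0,1]$. As an infimum of continuous functions of $c$, it also satisfies $\mu_0\ge\limsup_{c\to0}\mu_c$.

\begin{lemma}\label{minimizer}
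If $0<c<1$ and $\mu_c<Y_n$, then $J$ has a smooth positive radial minimizer $u\in H^1(\MM_c)$. For every locally Lipschitz $\xi(r)\ge0$ with $\xi(0)=0$,
\begin{equation}\label{stab}
\frac{E(u)}{\int u^p}\int\xi^2u^p\le(n-1)\int\Big(\xi'^2+\frac{k\xi^2}{\sh_c^2}\Big)u^2 .
\end{equation}
\end{lemma}

\begin{proof}
By symmetrization \cite[Lemma 2.1]{ADH3} there is a radial minimizing sequence $u_i\ge0$ with $\|u_i\|_p=1$. It is bounded in $H^1$. A distant unit ball has many disjoint rotated copies, so the $L^p$-norm of $u_i$ on it is small. Summing the local Sobolev inequalities shows that $\int_{r>\rho}u_i^p\to0$ as $\rho\to\infty$, uniformly in $i$.

If $u_i$ tended weakly to zero, we could cut it off near $r=\rho$ by \eqref{ims} and apply Aubin's inequality $(Y_n-\varepsilon)\|w\|_p^2\le a\|dw\|_2^2+C_{\varepsilon,\rho}\|w\|_2^2$ on a compact set. This would give $\mu_c\ge Y_n$. So a subsequence has a non-zero weak limit $u$. It is a minimizer by the Brezis--Lieb lemma, and it is smooth and positive by the usual regularity theory.

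Let $\omega_1,\dots,\omega_{k+1}$ be the coordinates of the polar direction in $S^k$, and let $f=\xi\omega_i$ with $\xi$ bounded and Lipschitz. Then $\int fu^p=0$. With $\mu=E(u)/\int u^p$, the second variation gives $E(fu)\ge(p-1)\mu\int f^2u^p$. The Euler--Lagrange equation gives $E(fu)=\mu\int f^2u^p+a\int|df|^2u^2$. Since $a/(p-2)=n-1$, summation over $i$ yields \eqref{stab}. The general case follows by truncation.
\end{proof}

\begin{lemma}\label{compare}
Let $A>0$ and $0<c_0<1$. Suppose that the inequality $\mu_c\ge Y_ne^{-A(1-c^2)}$ fails somewhere on $[c_0,1]$. Then there are $c\in[c_0,1)$ and a minimizer $u$ as in Lemma \ref{minimizer} with the following property. If $u_b$, $b\ge c$, are functions on $\MM_b$ with $u_c=u$, then the right derivative of $\log J(u_b)$ with respect to $b^2$ at $b=c$, if it exists, is at least $A$. In particular,
\begin{equation}\label{der1}
\frac mn-\frac{E_S(u)}{E(u)}\ge Ac^2 .
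\end{equation}
\end{lemma}

\begin{proof}
Let $c$ minimize $\log\mu_c-Ac^2$ on $[c_0,1]$. Then $c<1$ and $\mu_c<Y_n$, and $\log J(u_b)\ge\log\mu_b\ge\log J(u)+A(b^2-c^2)$. For \eqref{der1}, regard $\MM_b$, up to homothety, as $\MM_c$ with the sphere enlarged by the factor $b/c$, and take $u_b=u$. Then $J(u_b)\|u\|_p^2=(b/c)^{2m/n}\big(E(u)+(c^2/b^2-1)E_S(u)\big)$.
\end{proof}

\subsection{An estimate for small $k$}

\begin{proposition}\label{first}
For $0\le c\le1$ we have $\mu_c\ge Y_ne^{-A(1-c^2)}$, where
\[
A=\frac{k(k+1)(n+2)}{3n^2(n-2)(m-1)} .
\]
\end{proposition}

\begin{proof}
It suffices to treat $c>0$. If the inequality fails, take $c$ and $u$ from Lemma \ref{compare}, with $\|u\|_p=1$. By \eqref{der1},
\begin{equation}\label{l2}
\int u^2<\frac{\mu_c}{n(m-1)} .
\end{equation}
Put
\[
\psi(x)=x\coth x-1=\sum_{l\ge1}\frac{2x^2}{x^2+l^2\pi^2},\qquad \zeta(x)=\frac{\psi(x)}{\sinh^2x}.
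\]
The function $\psi$ increases, and $\psi/x^2$ decreases from $1/3$. Hence $\zeta\le1/3$ and $\psi'^2/(4\psi)\le\psi/x^2\le1/3$. From now on $\psi$ and $\zeta$ are evaluated at $cr$. Inequality \eqref{stab} with $\xi=\sqrt\psi/c$ gives
\begin{equation}\label{moment}
\frac{\mu_c}{c^2}\int\psi u^p\le(n-1)\int\Big(\frac13+k\zeta\Big)u^2 .
\end{equation}

Use polar coordinates to define $u_b=(\sh_c/\sh_b)^{k/2}u$ on $\MM_b$. An integration by parts in $r$ shows that, with integrals over $\MM_c$,
\[
E(u_b)=E(u)+\int(V_b-V_c)u^2,\qquad
\|u_b\|_p^p=\int\Big(\frac{\sh_c}{\sh_b}\Big)^{k(p-2)/2}u^p,
\]
where $V_b=\frac a4\big(k^2b^2+k(k-2)\sh_b^{-2}\big)-k(k+1)b^2$. At $b=c$ the derivatives of $\log\sh_b$ and $\sh_b^{-2}$ with respect to $b^2$ are $\psi/(2c^2)$ and $-\zeta$. By \eqref{moment} we may differentiate under the integrals. Lemma \ref{compare} and \eqref{moment} then give
\begin{align*}
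A\mu_c&\le k\int\Big(\frac{n-1}{n-2}\big(k-(k-2)\zeta\big)-(k+1)\Big)u^2+\frac{k\mu_c}{nc^2}\int\psi u^p\\
&\le k\int\Big(\frac{n-1}{n-2}\big(k-(k-2)\zeta\big)-(k+1)+\frac{n-1}n\Big(\frac13+k\zeta\Big)\Big)u^2 .
\end{align*}
The coefficient of $\zeta$ in the last bracket is $\frac{2(n-1)(n-k)}{n(n-2)}>0$, and at $\zeta=1/3$ the bracket equals $\frac{(k+1)(n+2)}{3n(n-2)}$. With \eqref{l2} we obtain $A\mu_c<A\mu_c$, a contradiction.
\end{proof}

\subsection{An estimate above the middle dimension}

\begin{proposition}\label{second}
There is an absolute constant $C$ such that for $3\le k\le n-3$
\[
\lambda_{n,k}\ge Y_n\exp\big(-C(2k+2-n)_+^2/n^3\big).
\]
\end{proposition}

\begin{proof}
In this proof $C$ denotes absolute constants.

\stp{Step 1: reduction to $k$ near $n/2$.}
For a manifold $V$ of dimension $d\ge3$ put $y(V)=\big(\frac{(d-2)\mu(V)}{4d(d-1)}\big)^{d/2}$. The product formula of \cite{ADH1} gives $y(V\times V')\ge y(V)y(V')$ for factors of dimension at least $3$ and non-negative scalar curvature. It is an inequality for compactly supported functions and does not need completeness.

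For $0<c\le1$ the space $\MM_c$ is conformal to the product of $\R^k$ and the cone $d\rho^2+c^2\rho^2g_{\Sp^m}$. This cone has non-negative scalar curvature and is conformal to $\R\times\Sp^m$. So $y(\MM_c)\ge y(\Sp^k)y(\Sp^{m+1})$. By Stirling's formula, $y(\Sp^d)(\pi e/2)^{-d/2}$ lies between two positive absolute constants. Hence $\mu_c\ge Y_ne^{-C/n}$.

This proves the proposition if $n$ is bounded or $k+1\ge0.51n$, and it is trivial if $k+1\le n/2$. So assume that $n$ is large and $n/2<k+1<0.51n$. For $c_k\le c\le1$ we then have
\begin{equation}\label{range}
k^2c^2\ge\frac{n^2}5,\qquad -\frac{s_c}{n-1}\le 2k+2-n\le\frac n{50},\qquad
1-c^2\le C\,\frac{2k+2-n}n .
\end{equation}
We will show that every minimizer $u$ as in Lemma \ref{minimizer} with $c\ge c_k$ satisfies
\begin{equation}\label{goal}
\Big|\frac mn-\frac{E_S(u)}{E(u)}\Big|\le C\,\frac{1-c^2}n .
\end{equation}
The proposition then follows from Lemma \ref{compare}, with $A$ a large absolute multiple of $(1-c_k^2)/n$.

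\stp{Step 2: normalization and decay.}
Put $v=u^{-2/(n-2)}$, and scale $u$ so that $v^{-2}g$ has scalar curvature $n(n-1)$, where $g$ is the metric of $\MM_c$. With $\Delta=\tr\nabla^2$, this means
\begin{equation}\label{veq}
2v\Delta v=n(1+|dv|^2)-\frac{s_c}{n-1}v^2 .
\end{equation}
Let $\av{\,\cdot\,}$ denote the mean value for the measure $v^{-n}\,dv^g$, and let $\chi=\cosh cr$.

Local elliptic estimates give $u\to0$ at infinity. By \eqref{gap}, for $kc<2\beta<kc+m-1$ the function $e^{-\beta r}$ is an $H^1$ supersolution near infinity of the linear equation satisfied by $u$. As $c<1$ we may take $2\beta=c(n-2)$. Since $E$ is coercive the comparison principle applies, and it shows that $\chi/v$ is bounded. The Harnack and Schauder estimates show that $|\nabla^iv|/v$ is bounded for each $i$. All integrands and boundary terms below are therefore $O(v^{4-n})=O(e^{-c(n-4)r})$. Since $n-4>k$, the integrations by parts are justified.

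\stp{Step 3: moments.}
Let $(i,F)$ be one of $(0,1)$, $(0,\chi^2)$, $(1,\chi)$. Multiplying \eqref{veq} by $Fv^{i-n}$ and integrating gives
\[
(n-2-2i)\av{Fv^i|dv|^2}=n\av{Fv^i}
+\Big\langle v^{i+2}\Big(\frac{2\Delta F}{n-2-i}-\frac{s_cF}{n-1}\Big)\Big\rangle ,
\]
and $\Delta F\le CnF$. The density $F\sh_c^k$ has logarithmic derivative at least $kc$, so $\int F|dw|^2\ge\frac14k^2c^2\int Fw^2$. For $w=v^{(2+i-n)/2}$ this and \eqref{range} give $\av{Fv^{i+2}}\le5\av{Fv^i|dv|^2}$. For large $n$ we conclude that
\[
\av{Fv^i|dv|^2}\le2\av{Fv^i},\qquad \av{Fv^{i+2}}\le10\av{Fv^i}.
\]
In particular $\av{v^2}\le10$. Now \eqref{stab} with $\xi=\sinh cr$ yields
\[
n\av{\chi^2-1}\le\av{(\chi^2+k)v^2}\le10\av{\chi^2}+10k .
\]
So $\av{\chi^2}\le C$, hence $\av{\chi v}\le C$, and finally
\begin{equation}\label{mom}
\av v\le C,\qquad\av{\chi v|dv|^2}\le C .
\end{equation}

\stp{Step 4: the traceless Ricci tensor.}
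Let $Z$ be the traceless Ricci endomorphism of $v^{-2}g$, and let $\pi$ be the projection onto $T\Sp^m$. Up to a multiple of the identity,
\[
Z=(m-1+kc^2)v^2\pi+(n-2)v\nabla^2v .
\]
The tensor $Z$ is divergence free for $v^{-2}g$, and the conformal Killing operator is conformally invariant. Thus $\av{\tr(Z\nabla X)}=0$ for the vector fields $X$ used below. Note that $\nabla^2\chi=c^2\chi(1-\pi)$.

First take $X=\chi\nabla v-\frac{m-1+kc^2}{(n-2)c^2}\,v\nabla\chi$. The terms with $\tr(Z\pi)$ cancel, and we get
\[
\Big\langle\frac\chi v|Z|^2\Big\rangle=\frac{(m-1)(1-c^2)}{c^2}\av{g(Z\nabla v,\nabla\chi)} .
\]
By $|\nabla\chi|\le\chi$, the Cauchy--Schwarz inequality and \eqref{mom}, the left side is at most $Cn^2(1-c^2)^2$. Using \eqref{mom} again, $\av{|Z|}\le Cn(1-c^2)$.

Next, $X=\nabla\log\chi$ gives $\av{\tr(Z\pi)}=-\av{\tanh^2(cr)\,g(Z\partial_r,\partial_r)}$. So $|\av{\tr(Z\pi)}|\le Cn(1-c^2)$.

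Finally, the trace over $T\Sp^m$ of the Ricci endomorphism of $v^{-2}g$ is
\[
m(m-1)v^2+(n-2)v\Delta_{\Sp^m}v+m\big(v\Delta v-(n-1)|dv|^2\big),
\]
and its mean value is $E_S(u)/\int u^p$. Since $E(u)=n(n-1)\int u^p$, we have $\av{\tr(Z\pi)}=n(n-1)\big(E_S(u)/E(u)-m/n\big)$. This proves \eqref{goal}.
\end{proof}

\section{Hyperbolic manifolds with widely separated homology generators}\label{sec.hyp}

We say that the tube of radius $R$ around a submanifold is \emph{embedded} if the normal exponential map embeds the disc bundle of radius $R$. The length of a curve $\gamma$ is $\ell(\gamma)$. Homology has integer coefficients.

\begin{theorem}\label{hyp}
Let $j\ge4$ and $A\ge1$. There is a closed, connected, stably parallelizable hyperbolic $j$-manifold $B$ of injectivity radius at least $A$, with a point $x$ and closed geodesics $\gamma_0,\dots,\gamma_l$, such that
\begin{enumerate}
\item the $\gamma_i$ generate $H_1(B)$;
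\item the ball of radius $A$ around $x$ and the tubes of radius $A\log\ell(\gamma_i)$ around the $\gamma_i$ are embedded and pairwise disjoint.
\end{enumerate}
\end{theorem}

\subsection{The lattice and its subgroups}

Consider the cocompact lattice in $SO_0(j,1)$ defined over $\Z[\sqrt2]$ by the form $x_1^2+\dots+x_j^2-\sqrt2x_0^2$. We use the following results.
\begin{itemize}
\item This lattice virtually embeds in a right-angled Coxeter group \cite{BHW}, so it is virtually RFRS \cite{Ag}. Its first $L^2$-Betti number vanishes \cite{Do}. By Kielak \cite{Ki}, an infinite finitely generated group with these two properties has a finite index subgroup that maps onto $\Z$ with finitely generated kernel.
\item Every closed hyperbolic manifold has a stably parallelizable finite cover \cite[p.~553]{Su}.
\item Suppose that the Zariski closure of a finitely generated subgroup of $GL_d(\Z)$ has perfect identity component. Then the Cayley graphs of its reductions modulo primes, for a fixed finite symmetric generating set, are expanders \cite{SV}.
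\end{itemize}
Hence there is a torsion-free finite index subgroup $\Gamma$ such that $\Gamma\backslash\HH^j$ is stably parallelizable and there is an epimorphism $\varphi:\Gamma\to\Z$ with finitely generated kernel $K$.

Fix $\tau\in\Gamma$ with $\varphi(\tau)=1$, a finite symmetric generating set $\mathcal S\ni1$ of $K$, and a point $o\in\HH^j$. Fix also a Lipschitz function $\Phi$ on $\HH^j$, called the \emph{height}, with $\Phi(o)=0$ and $\Phi(gz)=\Phi(z)+\varphi(g)$. In the rest of this section $C$ depends only on these data and on $A$.

Let $q$ be a large prime and $s=\log q$. Let $K_q\subset K$ be the kernel of reduction modulo $q$. It is normal in $\Gamma$. Put $\bar K=K/K_q$. Then:
\begin{itemize}
\item[(a)] Every $g\ne1$ in $K_q$ moves every point of $\HH^j$ by at least $s$.
\item[(b)] $e^{s/C}\le|\bar K|\le e^{Cs}$.
\item[(c)] $|U\mathcal S|\ge(1+1/C)|U|$ for all $U\subset\bar K$ with $|U|\le|\bar K|/2$.
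\end{itemize}
For (a), a non-zero entry of $g-1$ has field norm at least $q^2$ in absolute value, and its Galois conjugate is bounded. So $d(o,go)\ge2s-C$. Normality and cocompactness extend this to all points. For (b), the ball of radius $s/C$ in $K$ injects into $\bar K$ by (a), and $K$ has exponential growth because it is not amenable. For (c), view $\Gamma$ in $GL_{2j+2}(\Z)$ by restriction of scalars. By Borel density the identity component of its Zariski closure is semisimple. As $K\supset[\Gamma,\Gamma]$, the closure of $K$ has the same identity component, and \cite{SV} applies.

\subsection{Proof of Theorem \ref{hyp}}

Put
\[
P=s^{4jA},\qquad L=\lceil s^4P\rceil,\qquad R=2A\log s,\qquad R'=2A\log L .
\]
Let $X=K_q\backslash\HH^j$. The height descends to $X$, and $\bar K$ and $\tau$ act on $X$ by isometries. Define $B=X/\langle\tau^L\rangle$. This is a cover of $\Gamma\backslash\HH^j$ of degree $L|\bar K|$. Its injectivity radius is at least $s/2$, by (a) and because elements with $|\varphi|\ge L$ move points by at least $L/C$. Let $H$ be the image of $H_1(X)$ in $H_1(B)$. Then $H_1(B)$ is generated by $H$ and any loop with $\varphi=L$.

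\stp{Step 1: short generators with embedded tubes.}
We claim that $H_1(X)$ is generated by a set $\mathcal A$ of at most $C|\bar K|$ closed geodesics which have length at most $Cs$, lie in $\{|\Phi|\le Cs\}$, and have embedded tubes of radius $R$.

By (b) and (c) the Cayley graph of $\bar K$ has diameter at most $Cs$. So $K_q$ is generated by at most $C|\bar K|$ loops of length at most $Cs$ based at $o$. An essential loop of length at most $Cs$ lies within distance $Cs$ of the closed geodesic $\alpha$ homotopic to it.

Suppose that the tube of radius $R$ around $\alpha$ is not embedded. Then there is a path of length at most $2R$ between two points of $\alpha$ which is not homotopic to any path along $\alpha$ between the corresponding parameter values. It cuts $\alpha$ into two essential loops whose sum is homologous to $\alpha$ and whose total length is at most $\ell(\alpha)+4R$. By (a) each of them has length at most $\ell(\alpha)+4R-s\le\ell(\alpha)-s/2$. Replace $\alpha$ by the two corresponding closed geodesics and repeat. This stops after at most $C$ rounds, which proves the claim.

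\stp{Step 2: monotone paths.}
A \emph{monotone path} is a sequence $g_i\in\Gamma$ with $\varphi(g_i)=i$ and $g_{i+1}\in g_i\mathcal S\tau$. We have $|i-i'|/C\le d(g_io,g_{i'}o)\le C|i-i'|$. So by the Morse lemma a bi-infinite monotone path lies within Hausdorff distance $C$ of a geodesic line.

The image of $\Gamma o$ in $X$ has $|\bar K|$ points at each integer height. It is partitioned into $|\bar K|$ monotone paths $(g\tau^io)_{i\in\Z}$, $g\in\bar K$, which we call \emph{columns}. By (c), more than half of the points at a given height can be reached by monotone paths from any point at least $Cs$ lower, and likewise backwards from any point at least $Cs$ higher. Hence a monotone path can change from any column to any other within $Cs$ steps.

A curve of length at most $Cs$ comes within distance $3R'$ of at most $Cse^{3jR'}$ columns. This is bounded by a power of $s$. By (b) it is less than half of all columns.

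\stp{Step 3: choosing many generators at one height.}
For a subgroup $U\subset H$ let $\nu(U)$ be the rank of $H/U$. Alternatively, when only subgroups of finite index are considered, let $\nu(U)=\log|H/U|$. In both cases the \emph{gain} $\nu(U)-\nu(U+\Z\beta)$ of a class $\beta$ does not increase when $U$ grows.

Let $U$ and an integer $h$ be given. Consider the family of geodesics $\tau^h\delta\alpha$, indexed by $(\delta,\alpha)\in\bar K\times\mathcal A$. We claim that there are a column and a subfamily whose members are more than $2R$ from each other and more than $3R'$ from the column, such that adding them to $U$ lowers $\nu$ by at least $\nu(U)/(2P)$.

For a fixed member $\beta$ and a fixed $\alpha$, at most $Cs^2e^{2(j-1)R}$ elements $\delta$ bring $\tau^h\delta\alpha$ within distance $2R$ of $\beta$. So at most $(P-1)|\bar K|$ members of the family lie within distance $2R$ of $\beta$.

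Now choose a member $\beta_1$ of largest gain $\nu_1$, add it to the subgroup, and delete all members within distance $2R$ of it. Repeat until nothing is left. We obtain $\beta_1,\beta_2,\dots$ with gains $\nu_1,\nu_2,\dots$, and a final subgroup $U'$. A member deleted at step $i$ has gain at most $\nu_i$ with respect to $U'$. For each $\delta$ the set $\tau^h\delta\mathcal A$ generates $H$, so its gains with respect to $U'$ add up to at least $\nu(U')$. Summing over $\delta$ gives
\[
|\bar K|\,\nu(U')\le(P-1)|\bar K|\sum\nu_i .
\]
Since $\nu(U)=\nu(U')+\sum\nu_i$, we get $\sum\nu_i\ge\nu(U)/P$.

By Step 2 and averaging, there is a column such that the $\beta_i$ at distance more than $3R'$ from it carry at least half of $\sum\nu_i$. Discard the other $\beta_i$. This does not lower the gains of the remaining ones, and the claim follows.

\stp{Step 4: generating $H$.}
Start with $U=0$ and apply Step 3 at the heights $h=\lceil s^2\rceil,2\lceil s^2\rceil,\dots$, first with $\nu$ equal to the rank. Initially $\nu\le|\mathcal A|\le e^{Cs}$. So after at most $CsP$ rounds $H/U$ is finite.

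The group $H_1(B)/U$ is the first homology of the complex obtained from a lifted triangulation of $B$ by attaching discs along edge loops of length at most $Cs$. There are at most $CL|\bar K|$ edges. Apply Hadamard's inequality to a non-zero minor of maximal size of the boundary map from $2$-chains to $1$-chains. It shows that the torsion subgroup has order at most $(Cs)^{CL|\bar K|}$. Hence $\log|H/U|\le e^{Cs}$.

Now continue with $\nu=\log|H/U|$. After at most $CsP$ further rounds $\nu<\log2$, that is, $U=H$. Let $\gamma_1,\dots,\gamma_l$ be all the geodesics chosen. At the next height choose any point $x$, and a column at distance more than $3R'$ from it. All heights used are at most $Cs^3P<L/2$. So the tubes of radius $R$ around $\gamma_1,\dots,\gamma_l$ and the ball of radius $A$ around $x$ lie in $\{0<\Phi<L\}$, and they are embedded and disjoint in $B$.

\stp{Step 5: the last geodesic.}
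By Step 2 there is a monotone path from $g_0=1$ to some $g_L\in K_q\tau^L$ which, for each height $h$ used above, follows the column chosen there while $|\Phi-h|\le s^2/4$. Extend it by $g_{i+L}=g_Lg_i$. It lies within Hausdorff distance $C$ of the axis of $g_L$. This axis projects to a closed geodesic $\gamma_0$ in $B$ with $\varphi(\gamma_0)=L$ and $\ell(\gamma_0)\le CL$. Its distance from $x,\gamma_1,\dots,\gamma_l$ exceeds $2R'$.

Suppose that $g\in K_q\langle g_L\rangle=\pi_1(B)$ maps a point of the $R'$-neighbourhood of the axis into this neighbourhood. After multiplying $g$ by a power of $g_L$ we may assume $g\in K_q$. Then $d(gg_io,g_{i'}o)\le CR'$ for some $i,i'$. Comparing heights gives $|i-i'|\le CR'$. So $g$ moves $g_io$ by at most $CR'<s$, and $g=1$ by (a). Thus the tube of radius $R'$ around $\gamma_0$ is embedded.

For large $q$ we have $R'\ge A\log\ell(\gamma_0)$, and $R\ge A\log\ell(\gamma_i)$ for $i\ge1$. This proves Theorem \ref{hyp}. \qed

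\section{Gluing in a hyperbolic manifold}\label{sec.glue}

\subsection{Definition and statement of the result}

Fix $2\le k\le n-3$, a number $0<c<c_k$, and a finite list of closed Riemannian $n$-manifolds with Yamabe constant at least $\lambda>0$. Suppose that for a sequence of numbers $T\to\infty$ we are given the following data.
\begin{itemize}
\item[(G1)] A finite disjoint union $(Q,g)$ of copies of manifolds from the list. A closed $k$-dimensional submanifold $W=\coprod W_i\subset Q$ with an orthonormal normal framing. Numbers $T_i\ge T$ such that the tubes of radius $e^{-T_i/3}$ around the $W_i$ are embedded and disjoint.
\item[(G2)] A closed, possibly disconnected, hyperbolic $(k+1)$-manifold $B$ of injectivity radius at least $T$. Points or closed geodesics $Z_i\subset B$ whose tubes of radius $8T_i$ are embedded and disjoint.
\item[(G3)] Diffeomorphisms from $W_i$ to the unit normal bundle of $Z_i$. Let $h$ be the metric on $W$ induced by the Sasaki metrics, so that $(W,h)$ is locally isometric to $\Sp^k$ or $\R\times\Sp^{k-1}$. We require that $g|_W$ is uniformly equivalent to $h$, and that the inclusion $(W,h)\to Q$ and the framing have uniformly bounded derivatives of each order.
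\end{itemize}
Here and below, uniform bounds and constants $C$ are independent of $T$ and $i$. Let $G$ be the complement in $B$ of small open tubes around the $Z_i$, and put
\[
Q'=\big(Q\setminus(W\times\mathring D^{m+1})\big)\cup_{W\times S^m}(G\times S^m).
\]

\begin{theorem}\label{glue}
With $\mu_*=\inf_{c\le b\le1}\mu_b$ we have $\liminf_{T\to\infty}\sigma(Q')\ge\min\{\lambda,\mu_*\}$.
\end{theorem}

\subsection{Proof of Theorem \ref{glue}}

\stp{Step 1: the metric.}
Let $r$ be the distance to $W_i$ and $t=-\log r$. In normal exponential coordinates, $g$ differs from the product of $g|_W$ and the Euclidean metric by a tensor which vanishes on $W$ and has uniformly bounded derivatives. Hence for $t>T_i/3$
\begin{equation}\label{endQ}
r^{-2}g=dt^2+e^{2t}g|_W+g_{\Sp^m}+O(e^{-t}).
\end{equation}
If $\rho$ is the distance to $Z_i$ in $B$, then for $1\le\rho\le8T_i$
\begin{equation}\label{endB}
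c^{-2}g_B=c^{-2}d\rho^2+e^{2\rho}(2c)^{-2}h+O(e^{-2\rho}).
\end{equation}
In both formulas the error is measured in $C^2$ with respect to the main term.

Choose $f$ with $f(t)=t$ for $t\le3T_i$, with $f'=c$ for $t\ge4T_i$, and with $c\le f'\le1$ and $|f''|\le C/T$. Let $h_t$ be convex combinations which pass from $g|_W$ to $(2c)^{-2}h$ on $[3T_i,4T_i]$, with first and second $t$-derivatives $O(1/T)$. For $t\ge4T_i$ identify $\rho=f(t)$. Define $\bar g$ to be
\begin{align*}
&r^{-2}g&&\text{for }T_i/3<t\le2T_i,\\
&dt^2+e^{2f(t)}h_t+g_{\Sp^m}&&\text{for }3T_i\le t\le5T_i,\\
&c^{-2}g_B+g_{\Sp^m}&&\text{for $t\ge6T_i$ and on the rest of }G\times S^m .
\end{align*}
On the two remaining intervals cut off the errors in \eqref{endQ} and \eqref{endB}. Let $\Omega\subset Q'$ be the union of the regions $t>T_i$ and the rest of $G\times S^m$. Give $Q'$ a metric $g'$ which equals $g$ on the part of $Q$ outside the regions $t>2T_i$, and which is conformal to $\bar g$ on $\Omega$.

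Near a point of a neck with $t=t_0$, use normal coordinates of $h_{t_0}$ dilated by $e^{f(t_0)}$. On bounded sets $\bar g$ is then $C^2$-close to $dt^2+e^{2b(t-t_0)}|dx|^2+g_{\Sp^m}$ with $b=f'(t_0)$. This is the metric of $\MM_b$. Together with the bound on the injectivity radius of $B$, we obtain:
\begin{itemize}
\item[$(*)$] For each fixed $D$, the $\bar g$-ball of radius $D$ around any point of $\Omega$ is $o(1)$-close in $C^2$ to a domain in some $\MM_b$ with $c\le b\le1$, uniformly as $T\to\infty$.
\end{itemize}

\stp{Step 2: coercivity.}
We claim that for large $T$ and all $w$ with compact support in $(\Omega,\bar g)$,
\begin{equation}\label{coer}
\|w\|_{H^1}^2\le CE(w).
\end{equation}
On the necks $T_i\le t\le7T_i$ put $X=\frac k2f'\partial_t$. Then $\operatorname{div}X-|X|^2=\frac14k^2f'^2+o(1)$ and $\Scal=s_{f'}+o(1)$. If $w$ is supported in the necks, expanding $\int|\nabla w+wX|^2\ge0$ and using \eqref{gap} gives $E(w)\ge\frac12\|w\|_2^2$. Beyond $t=6T_i$ the scalar curvature is $s_c$, which is positive because $c<c_k$. Combine the two estimates by \eqref{ims}, with $\vartheta$ passing from $0$ to $\pi/2$ on $[6T_i,7T_i]$. The error is $O(T^{-2})\|w\|_2^2$, so $\|w\|_2^2\le CE(w)$. Since $\Scal$ is bounded, \eqref{coer} follows.

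\stp{Step 3: $\liminf\mu(\Omega,\bar g)\ge\mu_*$.}
Let $\|w\|_p=1$ and $E(w)\le\mu_*$. By \eqref{coer}, $\|w\|_{H^1}\le C$. Cover $\Omega$ by unit balls whose doubles have bounded overlap. Fix $\delta>0$, and call a ball \emph{heavy} if the $L^p$-norm of $w$ on it is at least $\delta$. There are at most $C\delta^{-p}$ heavy balls. By the local Sobolev inequality, the other balls together contribute at most $C\delta^{p-2}$ to $\int|w|^p$.

Let $\vartheta$ be the minimum of $\pi/2$ and $\delta$ times the distance to the heavy balls. By \eqref{ims} and \eqref{coer}, $E(w\cos\vartheta)\le E(w)+C\delta^2$. The components of $\{\vartheta<\pi/2\}$ have diameter bounded in terms of $\delta$. By $(*)$, each has Yamabe constant at least $\mu_*-\delta$ once $T$ is large. Adding over the components gives
\[
E(w)+C\delta^2\ge(\mu_*-\delta)\|w\cos\vartheta\|_p^2\ge(\mu_*-\delta)(1-C\delta^{p-2})^{2/p}.
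\]
Since $\delta$ is arbitrary, the assertion follows.

\stp{Step 4: conclusion.}
Let $u$ be a function on $(Q',g')$. Let $\vartheta$ grow linearly in $t$ from $0$ to $\pi/2$ on each region $T_i\le t\le2T_i$, and extend it by constants. Put $v=u\cos\vartheta$ and $w=u\sin\vartheta$. We regard $v$ as a function on $Q$ and $w$ as a function on $\Omega$. If $\mathcal N$ is the union of these regions, then \eqref{ims} gives
\begin{equation}\label{split}
E(u)\ge E(v)+E(w)-\frac C{T^2}\int_{\mathcal N}r^{-2}(v^2+w^2)\,dv^g .
\end{equation}
By \eqref{coer} and conformal covariance, $\int_{\mathcal N}r^{-2}w^2\,dv^g\le CE(w)$.

For $0<\varepsilon\le1$ and functions on $\R^{m+1}$ we have
\[
\int_{|y|\le\varepsilon^3}|y|^{-2}v^2\le C\int_{|y|\le\varepsilon}\big(|dv|^2+v^2\big).
\]
For $v$ of mean zero on the larger ball this follows from the Hardy and Poincar\'e inequalities. For constant $v$ it holds because $3(m-1)\ge m+1$. Apply it on the normal discs of $W_i$ with $\varepsilon=e^{-T_i/3}$. Since the components of $Q$ come from a finite list with positive Yamabe constants, we get $\int_{\mathcal N}r^{-2}v^2\,dv^g\le C\|v\|_{H^1(Q)}^2\le CE(v)$.

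Now \eqref{split} and Step 3 give
\[
E(u)\ge(1-o(1))\big(\lambda\|v\|_p^2+\mu_*\|w\|_p^2\big).
\]
As $\|u\|_p^2=\|v^2+w^2\|_{p/2}\le\|v\|_p^2+\|w\|_p^2$, the theorem follows. \qed

\section{Proof of Theorems \ref{main} and \ref{strong}}\label{sec.proof}

\subsection{Removing the extra topology}

Write $I=[0,1]$.

\begin{lemma}\label{cob}
Let $j\ge4$ and $m\ge2$. Let $B_0$ be a compact, connected, stably parallelizable $j$-manifold with boundary $S^{j-1}$ and $H_1(B_0)=0$. Let $Y=\partial(B_0\times I)$ and $Y_0=Y\setminus\mathring D^j$. Then $D^j\times S^m$ is obtained from $Y_0\times S^m$, relative to the boundary, by surgeries of dimension at most $j-2$.
\end{lemma}

\begin{proof}
Put $n=j+m$. We first find a compact manifold $V$ with $\partial V=Y\times S^m$ such that the pair $(V,D^j\times S^m)$ is $(m+1)$-connected.

Suppose that $j\ge m+3$. Start with the stably parallelizable manifold $B_0\times I\times S^m$ and its projection to $S^m$. Since $2(m+2)\le n+1$, interior surgery below the middle dimension \cite[Theorem 1.2]{Wa1} turns this into an $(m+2)$-connected map $V\to S^m$. Its restriction to $D^j\times S^m$ is a homotopy equivalence. So $D^j\times S^m\to V$ is an isomorphism on $\pi_i$ for $i\le m+1$.

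Suppose that $j\le m+2$. The manifold $B_0\times I\times D^m$ is parallelizable and has boundary, so it immerses in $\R^{n+1}$ by Hirsch's theorem. It has a spine of dimension at most $j-1$, and $2(j-1)<n+1$. So a generic immersion embeds a neighbourhood of the spine, and hence a copy of the whole manifold. In particular $Y\times D^{m+1}$ embeds in $S^{n+1}$. Let $V$ be the complement of its interior. It is simply connected, because $Y$ has codimension at least three. By Alexander duality, $\tilde H_i(V)=0$ for $i<m$, the group $H_m(V)\cong\Z$ is generated by $S^m$, and
\[
H_{m+1}(V)\cong H^{j-1}(Y)\cong H_1(Y)=0 .
\]
The relative Hurewicz theorem gives the required connectivity.

Now regard $V$ as a cobordism, relative to the boundary, from $D^j\times S^m$ to $Y_0\times S^m$. By Wall \cite[Theorem 3]{Wa2}, a cobordism which is $d$-connected relative to one end, with $d\le\dim V-4$, can be built on that end without handles of index at most $d$. This applies with $d=m+1$, since $j\ge4$. The dual handles, attached to $Y_0\times S^m$, have index at most $n+1-(m+2)=j-1$. Those of index zero can be cancelled because $V$ is connected. The others give surgeries of dimension at most $j-2$.
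\end{proof}

\subsection{Proof of Theorem \ref{strong}}

Let $N$ be obtained from $M$ by surgery on $S^k\times D^{m+1}\subset M$, where $3\le k\le n-3$. Put $j=k+1$ and $M_\circ=M\setminus(S^k\times\mathring D^{m+1})$, so that $N=M_\circ\cup(D^j\times S^m)$. If $\sigma(M)\le0$, then $\sigma(N)\ge\sigma(M)$ by \eqref{adh}. Otherwise fix
\[
0<\lambda<\min\{\sigma(M),\Sigma_{n,k-1},\lambda_{n,k}\}.
\]
It suffices to show that $\sigma(N)\ge\lambda$. By continuity there is $0<c<c_k$ with $\inf_{c\le b\le1}\mu_b\ge\lambda$.

\stp{Step 1: two fixed manifolds.}
Let $\Pi=(S^k\times I)\setminus\mathring D^j$. It is built from a collar of $\partial D^j$ and one handle of index $k$. Hence
\[
M'=M_\circ\cup_{\partial D^j\times S^m}(\Pi\times S^m)\cup(S^k\times\partial I\times D^{m+1})
\]
is obtained from $M$ by a surgery of dimension $k-1$. The manifold $F=S^{m+2}\times S^{k-1}$ is obtained from $S^n$ by a surgery of dimension $k-2$. So $M'$ and $F$ carry metrics with Yamabe constant at least $\lambda$. We fix them now, before choosing the hyperbolic manifold.

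\stp{Step 2: long circles in $F$.}
Fix an embedded torus $\R^2/\Z^2\subset S^{m+2}$ with trivial normal bundle. For an integer $L\ge1$ let $C_L$ be the circle $\theta\mapsto(\theta,\theta/L)$, $\theta\in\R/L\Z$. Since $m+2\ge4$, it is isotopic to a great circle. Each of its two homotopy classes of oriented normal framings has a representative with derivatives bounded independently of $L$: take the framing induced by the torus, with or without a full twist on a unit segment. Choose the class which corresponds to the standard framing of the great circle.

This gives a framed submanifold $W_L=C_L\times S^{k-1}\subset F$ with
\begin{equation}\label{compl}
F\setminus(W_L\times\mathring D^{m+1})\cong D^2\times S^{k-1}\times S^m,
\end{equation}
compatibly with the product structures of the boundaries. We make the framing orthonormal for the metric of $F$. The embeddings of the $W_L$ have uniformly bounded local geometry, and different local sheets are at distance at least $1/(CL)$. So the tube of radius $1/(CL)$ around $W_L$ is embedded, for a suitable $C$ independent of $L$.

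\stp{Step 3: gluing.}
For large $A$ take $B$, $x$ and $\gamma_0,\dots,\gamma_l$ from Theorem \ref{hyp}, and put $\ell_i=\ell(\gamma_i)\ge2A$. Choose normal framings of the $\gamma_i$ such that surgery on these circles preserves stable parallelizability \cite[Lemma 5.4]{KM}. The exponential map of $\operatorname{Spin}(k)$ is onto from a bounded set. So within its homotopy class each framing can be chosen to rotate, relative to parallel transport, with constant angular velocity at most $C/\ell_i$.

Let $B_0$ be the result of these surgeries on $B$, with an open ball around $x$ removed. Thus $B_0$ is the complement of that ball and of tubes around the $\gamma_i$, with a copy of $D^2\times S^{k-1}$ attached for each $i$. Since $j\ge4$, the group $H_1(B_0)$ is the quotient of $H_1(B)$ by the classes of the $\gamma_i$. So $H_1(B_0)=0$.

We apply Theorem \ref{glue} to two copies of $B$, with $T=\log A$. Let $Q$ consist of $M'$ and $2(l+1)$ copies of $F$. Match the two spheres $S^k\times\partial I\subset M'$ with the unit tangent spheres at the two copies of $x$, by the same isometry, and give them the parameter $T$. Match each copy of $\gamma_i$ with $W_{\lceil\ell_i\rceil}$ in its own copy of $F$, using the framing and a constant speed parametrization. Give it the parameter $T_i=4\log\ell_i$.

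For large $A$ we have $e^{-T_i/3}=\ell_i^{-4/3}\le1/(C\lceil\ell_i\rceil)$, and also $8T_i\le A\log\ell_i$ and $8T\le A$. So (G1)--(G3) hold. By \eqref{compl} the glued manifold is
\[
Q'=M_\circ\cup\big((B_0\cup\Pi\cup B_0)\times S^m\big)=M_\circ\cup(Y_0\times S^m),
\]
with $Y_0$ as in Lemma \ref{cob}. Theorem \ref{glue} gives $\sigma(Q')\ge\lambda-o(1)$ as $A\to\infty$.

\stp{Step 4: conclusion.}
By Lemma \ref{cob}, $N$ is obtained from $Q'$ by surgeries of dimension at most $k-1$. Hence $\sigma(N)\ge\min\{\sigma(Q'),\Sigma_{n,k-1}\}$. Letting $A\to\infty$ gives $\sigma(N)\ge\lambda$. \qed

\subsection{Proof of Theorem \ref{main}}

By \eqref{adh} we have $\Sigma_{n,2}\ge\min\{\Lambda_{n,1},\Lambda_{n,2}\}$. Since $n\ge6$, the explicit bound in (1) follows from \eqref{known} and Proposition \ref{first} with $k=1,2$.

For $3\le k\le n/2-1$ we have $\lambda_{n,k}=Y_n$, so Theorem \ref{strong} gives $\Sigma_{n,k}\ge\Sigma_{n,k-1}$. The opposite inequality holds by definition. This proves (1).

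For general $k\ge3$, Theorem \ref{strong} gives $\Sigma_{n,k}\ge\min\{\Sigma_{n,2},\lambda_{n,3},\dots,\lambda_{n,k}\}$. Now (2) follows from (1), Proposition \ref{second} and $Y_n\le Cn$. \qed

\appendix
\section{Proof of Proposition \ref{upper}}

The first inequality is part of \eqref{known}. For the second put $h=(k+1)/2$ and $y=n-2-h$. Test $J$ on $\R^{k+1}\times\Sp^m$ with the dilates of $(1+|x|^2)^{-(n-2)/2}$. Using $\int(1+|x|^2)^{-b}dx=\pi^h\Gamma(b-h)/\Gamma(b)$ and optimizing the dilation, we find $(\mu_0/Y_n)^{n/2}\le e^{\Psi(h)}$, where
\[
e^{\Psi(h)}=\frac{(m-1)^{m/2}}{(n-1)^{n/2}}\,(2y)^h\,
\frac{\Gamma(n-h)\,\Gamma(\frac{n+1}2)}{\Gamma(n)\,\Gamma(\frac{m+1}2)}
\Big(\frac{(n-1)(n-2)}{y(y+1)}\Big)^{n/2}.
\]
Regard $h$ as a real variable, with $m=n-2h$. Then $\Psi(0)=0$. By Binet's formula the function
\[
\beta(z)=\log z+\frac1{2z}-\frac{\Gamma'(z+1)}{\Gamma(z+1)}
=\int_0^\infty\frac{2t\,dt}{(t^2+z^2)(e^{2\pi t}-1)}
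\]
is decreasing. Since $y\ge(m-1)/2$, differentiation gives
\[
\Psi'(h)=\beta(y)-\beta\Big(\frac{m-1}2\Big)+\frac{1-h}{2y(y+1)}\le\frac{1-h}{2(n-3)(n-2)} .
\]
Hence
\[
\Psi(h)\le\frac{h(2-h)}{4(n-2)(n-3)}=-\frac{(k+1)(k-3)}{16(n-2)(n-3)},
\]
which is the assertion. \qed

\end{document}
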